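\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\tf}{\tfrac}
\newcommand{\ti}{\tilde}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Convergence to the vortex for the Gross--Pitaevskii equation]{Convergence to the vortex at arbitrary energy for the 2D equivariant Gross--Pitaevskii equation}
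\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q55, 35Q56, 35B40, 37K40}

\begin{abstract}
We study the Gross--Pitaevskii equation on the plane in the equivariant class of any degree $n\ge1$. We prove that every solution of finite renormalized energy converges locally to the Ginzburg--Landau vortex as $t\to\pm\infty$, up to a phase. No smallness, extra decay or extra regularity is assumed. The convergence follows from an integrated local energy decay estimate whose constant depends on the solution only through its degree and energy. The same estimate gives uniform $H^2$ bounds for regular data. Away from the vortex core we adapt the localized virial estimates introduced by Guo and Nakanishi for the Zakharov system. In the core we use a new virial identity of higher order, which is coercive for solutions of any size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

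This paper is about the large time behavior of solutions to the 2D Gross--Pitaevskii equation
\begin{equation}\label{GP}
 i\p_t\psi+\Delta\psi=(|\psi|^2-1)\psi,\qquad \psi(t,x):\R\times\R^2\to\C,
\end{equation}
with $|\psi|\to1$ as $|x|\to\infty$. It is a basic model for superfluids, Bose--Einstein condensates and defocusing optical media.

Write $x=(r\cos\vartheta,r\sin\vartheta)$. The flow preserves the class of \emph{equivariant} functions $e^{in\vartheta}u(r)$ of degree $n$. We take $n\ge1$, since negative degrees are obtained by reflection. Each of these classes contains a stationary solution, the Ginzburg--Landau vortex $V_n=e^{in\vartheta}U(r)$, where
\begin{equation}\label{eqU}
 U''+\frac{U'}r-\frac{n^2}{r^2}U+(1-U^2)U=0,\qquad U(0)=0,\quad U(\infty)=1 .
\end{equation}
The Ginzburg--Landau energy $\int_{\R^2}[|\nabla\psi|^2+\frac12(|\psi|^2-1)^2]dx$ of $V_n$ is infinite. Subtracting it from that of an equivariant $\psi$, and dividing by the vortex as in Mironescu \cite{M96}, one obtains the renormalized energy
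\begin{equation}\label{defE}
 E(\psi):=\frac1{2\pi}\int_{\R^2}\Big[U^2\Big|\nabla\frac{\psi}{V_n}\Big|^2+\frac12\big(|\psi|^2-U^2\big)^2\Big]dx .
\end{equation}
It vanishes only for $\psi=e^{i\beta}V_n$ with a constant $\beta\in\R$. The energy space is
\[
 \HH_n:=\{\psi=V_n\,z(r)\mid z\in H^1_{loc}((0,\infty);\C),\ E(\psi)<\infty\}.
\]
It contains every equivariant function in $V_n+H^1(\R^2)$. By the work of B\'ethuel and Smets \cite{BS}, each $\psi(0)\in\HH_n$ generates a global solution, and $E$ is conserved (see Section \ref{ss:cauchy}).

The stability of vortices has a long history. Their variational properties were studied in \cite{M95,M96,OS,DFK}, and the linearized dynamics by Weinstein and Xin \cite{WX}. Gravejat, Pacherie and Smets \cite{GPS} proved the orbital stability of $V_1$ without symmetry. Collot, Germain and Pacherie \cite{CGP} and L\"uhrmann, Schlag and Shahshahani \cite{LSS} developed the Fourier analysis of the equivariant linearization around $V_1$, as a step towards asymptotic stability. Around the constant state in 3D, small solutions scatter if they are localized \cite{GNT} or radial \cite{GHN}. In 2D there are traveling waves of arbitrarily small energy \cite{BGS}. Some regimes in which breathers on a nonzero background cannot exist were found in \cite{AC}.

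These stability results concern small perturbations. A large equivariant solution may contain dark rings, or big regions where the density is far from that of the vortex. The question is whether it still relaxes to the vortex, or whether some energy can stay trapped forever, for instance as a breather. To our knowledge this was open for every degree. We show that relaxation always takes place.

\begin{thm}\label{thm:conv}
Let $n\ge1$ and let $\psi$ be the solution of \eqref{GP} with any $\psi(0)\in\HH_n$. There is a continuous function $\beta:\R\to\R$ such that, as $t\to\pm\infty$,
\begin{enumerate}
\item $e^{-i\beta(t)}\psi(t)\to V_n$ weakly in $H^1_{loc}(\R^2)$, hence strongly in $H^s_{loc}(\R^2)$ for all $s<1$, and uniformly on compact subsets of $\R^2\setminus\{0\}$;
\item $|\psi(t)|^2-U^2\to0$ in $L^q(\R^2)$ for all $2<q<\infty$.
\end{enumerate}
\end{thm}

This is a consequence of the following estimate, which is our main result.

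\begin{thm}\label{thm:led}
For any $n\ge1$, $E>0$ and $\de>0$ there is $C(n,E,\de)<\infty$ such that every solution of \eqref{GP} with $\psi(0)\in\HH_n$ and $E(\psi(0))\le E$ satisfies
\begin{equation}\label{led}
 \int_\R\int_{\R^2}\frac1{\LR{x}^{1+\de}}\Big[U^2\Big|\nabla\frac{\psi}{V_n}\Big|^2+\big(|\psi|^2-U^2\big)^2\Big]dx\,dt\le C(n,E,\de).
\end{equation}
\end{thm}

In particular, the vortices $e^{i\beta}V_n$ are the only solutions in $\HH_n$ that are periodic in time, even up to a phase. The estimate also excludes growth of the second derivatives.

\begin{thm}\label{thm:H2}
Let $\psi$ be as in Theorem \ref{thm:led}, and assume that $\Delta\psi(0)\in L^2(\R^2)$. Then
\[
 \sup_{t\in\R}\|\Delta\psi(t)\|_{L^2}\le C(n,E)\big(1+\|\Delta\psi(0)\|_{L^2}\big).
\]
Moreover, as $t\to\pm\infty$, we have $e^{-i\beta(t)}\psi(t)\to V_n$ strongly in $H^1_{loc}\cap L^\infty_{loc}(\R^2)$, and $|\psi(t)|\to U$ uniformly on $\R^2$.
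\end{thm}

\begin{rem}
The convergence has to be local, because $E$ is conserved. This is the notion of asymptotic stability used for kinks in \cite{KMM} and for dark solitons in \cite{BGSm}. We do not describe the radiation that leaves every compact set, and we do not claim that $\beta(t)$ has a limit. Equivariance is used throughout. Without it, vortices of degree $n\ge2$ are not minimizers of the energy \cite{OS}.
\end{rem}

The proof starts from an idea of Guo and Nakanishi \cite[Sections 2 and 7]{GN} for the Zakharov system. They write the acoustic component as the divergence of a vector field $\mathbf b$ (see also \cite{CN}), and obtain a family of virial identities that differ by multiples of $\LR{\mathbf b|\p_t\mathbf b}$. They then choose the parameter and a slowly degenerating weight so that the cut-off errors are absorbed, using a Hardy inequality for $x\cdot\mathbf b/|x|^2$. The result is a monotone quantity for solutions that have no compactness. There are three difficulties in bringing this to \eqref{GP}.

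\begin{itemize}
\item Sound waves in the far field.

At low frequency, \eqref{GP} is a quadratic wave equation on $\R^2$. The energy controls the gradient of the phase but not the phase itself, so the usual Morawetz estimate is not available. Here we follow \cite{GN}, with the potential $b$ of the density fluctuation. The free parameter allows a weight that first grows like $r^2$ and then saturates. The estimate reduces \eqref{led} to a bound in a fixed disc. It also shows that the energy in $r\sim R$ is smaller than that in the disc by a factor $R^{-1}$, after integration in time and up to a constant.

\item Large amplitude in the core.

Near the origin the solution is not close to the vortex and may vanish, so the preceding virial has no sign there and is not even defined. We use the density
\[
 \im(\bar\psi_x\psi_{xx})+\tf32(|\psi|^2-1)\im(\bar\psi\psi_x),
\]
which is conserved for the integrable 1D equation \cite{ZS,BGSS}, and we apply it to the quotient $\psi/V_n$. The curvature and the vortex destroy the conservation law. However, the virial with weight $r$ turns out to be coercive for every $n$ and every amplitude, thanks to two monotonicity properties of $U$.

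\item Loss of regularity.

The second virial is not defined on the energy space. As in the $I$-method \cite{CKSTT}, we apply it to a smoothed solution. We smooth by averaging in time, which is local in space and leaves the vortex unchanged. The averaging and the cut-off produce errors that grow with $r$, and the growing weight in the first estimate is just what is needed to absorb them.
\end{itemize}

Section \ref{s:pre} contains the properties of $U$ and of the energy space. The two virial estimates are proved in Sections \ref{s:core} and \ref{s:ext}. They are combined in Section \ref{s:led} to prove Theorem \ref{thm:led}. Theorems \ref{thm:conv} and \ref{thm:H2} are proved in Section \ref{s:conv}.

\subsection{Notation}
We fix $n\ge1$ and an upper bound $E$ for the energy. The constants $c,C$, and those implicit in $\lec$, $\sim$ and $O(\cdot)$, depend only on $n$ and $E$. A constant such as $C_R$ may also depend on its subscript and on $\de$. We put $\LR r=(1+r^2)^{1/2}$ and
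\begin{equation}\label{defk}
 \ga:=U^2,\qquad m:=r\ga,\qquad k:=\frac{r\ga'}{\ga},\qquad A:=-k',\qquad \mu:=\frac{m'}m=\frac{1+k}r .
\end{equation}
\emph{A spatial integral written without a differential is taken with respect to $m\,dr$}:
\[
 \int f:=\int_0^\infty f(r)\,m(r)\,dr,\qquad \|f\|^2:=\int|f|^2 .
\]
For functions of $r$ we define
\[
 \dv f:=f_r+\mu f,\qquad \LL f:=\dv f_r,\qquad f^\sharp:=\mu f-f_r .
\]
For real $Y$, and in the absence of boundary terms, we have
\begin{equation}\label{ibp}
 \int f\dv v=-\int f_rv,\qquad \int Y\re(\bar v\dv v)=\frac12\int Y^\sharp|v|^2 .
\end{equation}
Finally, $\kappa$ is a smooth non-increasing function with $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$, and $\kappa_R(r):=\kappa(r/R)$.

\section{The vortex and the energy space}\label{s:pre}

\subsection{Monotonicity of the profile}
We use the following facts from \cite{CEQ,HH}. We have $0<U<1$ and $U'>0$ on $(0,\infty)$, and $r^{-n}U$ extends to a smooth positive even function on $\R$. As $r\to\infty$,
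\[
 U=1-\frac{n^2}{2r^2}+O(r^{-4}),\qquad U'=O(r^{-3}).
\]
Hence $k$ is smooth, even and positive, with $k(0)=2n$ and $k=O(r^{-2})$.

\begin{lem}\label{lem:U}
We have $A=O(r^{-3})$ as $r\to\infty$. For all $r>0$,
\begin{equation}\label{Uineq}
 \dv A=4(1-\ga)-2k\ga,\qquad 0<A\le2r(1-\ga),\qquad A^\sharp\ge0 .
\end{equation}
\end{lem}

\begin{proof}
In terms of $k=2rU'/U$, equation \eqref{eqU} reads
\begin{equation}\label{ric}
 rA=\tf12k^2-2n^2+2r^2(1-\ga).
\end{equation}
This gives the decay of $A$. Differentiating, we get $(rA)'=-kA+4r(1-\ga)-2rk\ga$, which is the formula for $\dv A$.

The function $y:=mA$ tends to $0$ as $r\to0$ and as $r\to\infty$, and $y'=m\ga(4/\ga-4-2k)$. At a critical point we therefore have $y''=m\ga(2A-4k/m)$. If $y\le0$ somewhere, then $y$ has an interior minimum where $A\le0$. There $y''<0$, which is impossible. Thus $A>0$. It follows that $k\le2n$, and then \eqref{ric} gives $A\le2r(1-\ga)$.

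Now let $q:=A/m>0$, so that $A^\sharp=-mq'$. The formula for $\dv A$ at $r=0$ gives $A'(0)=2/(n+1)$. Hence $q\to\infty$ as $r\to0$, while $q\to0$ as $r\to\infty$. The same formula can be written as $rq'+2(1+k)q=4/\ga-4-2k$, and its derivative is
\begin{equation}\label{eqq}
 rq''+(3+2k)q'=2m\big[q(q+1)-2k/m^2\big].
\end{equation}
Suppose that $q'(r_0)>0$. Then $q$ has a local minimum at some $r_1<r_0$ and a local maximum at some $r_2>r_0$, with $q(r_1)<q(r_2)$. By \eqref{eqq}, $q(q+1)\ge2k/m^2$ at $r_1$ and $q(q+1)\le2k/m^2$ at $r_2$. Since $k/m^2$ is decreasing, we get $q(r_1)\ge q(r_2)$, a contradiction.
\end{proof}

\subsection{Bounds by the energy}
To a function $z(r)$ we associate
\begin{equation}\label{quant}
\begin{gathered}
 w:=z_r,\qquad g:=\LL z,\qquad \rho:=|z|^2,\qquad \eta:=\rho-1,\qquad \s:=\ga\eta,\\
 j:=\im(\bar zw),\qquad e:=|w|^2+\tf12\ga\eta^2 .
\end{gathered}
\end{equation}
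For $\psi=V_nz$ we have $\s=|\psi|^2-U^2$ and $E(\psi)=\int e$. Note the identities
\begin{equation}\label{alg}
 \rho|w|^2=j^2+\tf14\eta_r^2,\qquad \re(\bar zg)=\tf12\LL\eta-|w|^2 .
\end{equation}
The potential $b$ of $\eta$ and the mean $\zeta$ of $\s$ are defined by
\begin{equation}\label{defb}
 b:=\frac1m\int_0^r\eta\,m\,dr,\qquad \zeta:=\frac{\ga b}r=\frac1{r^2}\int_0^r\s\,r\,dr .
\end{equation}
They satisfy $\dv b=\eta$ and $r\zeta_r=\s-2\zeta$.

\begin{lem}\label{lem:bd}
Let $\psi=V_nz\in\HH_n$ with $E(\psi)\le E$. Then
\begin{equation}\label{ptw}
 U|z|\lec1,\qquad |\s|+|\zeta|\lec\LR r^{-1/2},\qquad \|\psi\|_{H^1(|x|<\ell)}\le C_\ell\quad(\ell>0).
\end{equation}
For $r\le1$, the function $H(r):=\int_r^1U(s)|w(s)|\,ds/s$ satisfies
\begin{equation}\label{estH}
 U|z-z(1)|\lec rH,\qquad \int_0^1H^q\,r\,dr\lec\int_0^1|Uw|^q\,r\,dr\quad(q=2,4).
\end{equation}
If $p\ge0$ is a $C^1$ function on $[0,\infty)$ with $rp'\le p$, then
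\begin{equation}\label{hardy}
 \int p\,\zeta^2\le\int_0^\infty p\,\zeta^2\,r\,dr\le4\int p\,\ga\eta^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $P(a):=\int_1^a|s^2-1|\,ds$. Since $|z|\to1$ along a sequence $r\to\infty$, we have
\[
 |P(|z(r)|)|\le\int_r^\infty|\eta||w|\,dr\lec r^{-1}\qquad(r\ge1).
\]
Hence $|z|\lec1$ and $\eta^2\lec r^{-1}$ for $r\ge1$.

The first bound in \eqref{estH} follows from $U(r)/U(s)\lec r/s$ for $r\le s\le1$. The second follows from Minkowski's inequality, since $H(r)=\int_1^{1/r}|Uw|(ar)\,da/a$. By Cauchy--Schwarz we also have $rH\lec1$. Together with $|\nabla\psi|\lec U|w|+U|z|/r$, these bounds give \eqref{ptw}.

Finally, $\s=2\zeta+r\zeta_r$ implies, for every $\ell>0$,
\[
 \int_0^\ell p\,\zeta\s\,r\,dr=\tf12\ell^2(p\zeta^2)(\ell)+\int_0^\ell\big(p-\tf12rp'\big)\zeta^2\,r\,dr\ge\frac12\int_0^\ell p\,\zeta^2\,r\,dr .
\]
Then \eqref{hardy} follows from Cauchy--Schwarz and $\s^2r=\ga\eta^2m$.
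\end{proof}

\subsection{The equation for the quotient}\label{ss:cauchy}
The result of \cite{BS} is as follows. Let $\Phi\in L^\infty(\R^2)$ satisfy $\nabla^l\Phi\in L^2$ for all $l\ge2$, $\nabla|\Phi|\in L^2$ and $1-|\Phi|^2\in L^2$. Then for each $\varphi(0)\in H^1(\R^2)$, equation \eqref{GP} has a unique solution $\psi=\Phi+\varphi$ with $\varphi\in C(\R;H^1)$. The equation for $\varphi$ is an $H^1$-subcritical Schr\"odinger equation with a polynomial nonlinearity, smooth bounded coefficients and a source in $H^\infty$. So the standard local theory gives continuous dependence in $C(I;H^1)$ for compact intervals $I$, and persistence of $H^l$ regularity.

This covers every $\psi(0)=V_nz\in\HH_n$. Indeed, by \eqref{ptw} we can write $z=|z|e^{i\theta}$ for large $r$. Extend $\theta$ by a constant to the remaining disc, so that $\nabla\theta\in L^2(\R^2)$, and let $\Theta$ be a radial mollification of $\theta$. Then $\nabla\Theta\in H^\infty$ and $\theta-\Theta\in H^1$. Hence $\Phi:=e^{i\Theta}V_n$ is admissible and $\psi(0)-\Phi\in H^1$. The solution is equivariant by uniqueness.

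We call the solution \emph{smooth} if $\varphi(0)\in H^\infty$. In that case $z=\psi/V_n$ is smooth in $(t,r)$ and even in $r$, so our integrations by parts have no boundary terms at $r=0$. By \eqref{eqU}, it solves
\begin{equation}\label{eqz}
 z_t=i(g-\s z),
\end{equation}
and therefore $\p_t\int e=-2\re\int\bar z_t(g-\s z)=0$. For equivariant $\varphi$ we have $U|\p_r(\varphi/V_n)|\lec|\nabla\varphi|$. So the map $\varphi\mapsto e$ is continuous from equivariant $H^1$ to $L^1(m\,dr)$. Thus $E$ is conserved for all solutions, and \emph{it suffices to prove \eqref{led} for smooth solutions}.

From \eqref{eqz} and \eqref{alg} we obtain
\begin{equation}\label{laws}
 \eta_t=-2\dv j,\qquad b_t=-2j,\qquad j_t=\tf12(\LL\eta)_r-2\dv|w|^2-\rho\,\s_r .
\end{equation}
Hence, for a real multiplier $Z$,
\begin{equation}\label{mom}
 \int Zj_t=\int\big[\tf12(\dv Z)_r\,\eta_r+2Z_r|w|^2-Z\rho\,\s_r\big].
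\end{equation}
We also record that, for a real weight $Y$ and a piecewise linear continuous function $f$,
\begin{equation}\label{ibp2}
 -\int Yf(\eta)\re(\bar zg)=\int\big[Yf(\eta)|w|^2+\tf12Yf'(\eta)\eta_r^2+\tf12Y'f(\eta)\eta_r\big].
\end{equation}

\section{Higher order virial identity}\label{s:core}

\subsection{The identity}
Let $X=r\chi(r)$, where $\chi$ is smooth, even and compactly supported. Put $p:=X'$ and $\tau:=\chi-p=-r\chi'$, and define
\begin{equation}\label{defW}
 W_X(z):=\int X\big[\im(\bar wg)+\tf32\ga\eta j\big].
\end{equation}

\begin{prop}\label{prop:id}
Every smooth solution of \eqref{eqz} satisfies
\begin{equation}\label{id}
\begin{split}
 \p_tW_X(z)={}&\int p\,\big[2|g|^2-3\ga\eta\re(\bar zg)+\ga^2\eta^2(\tf12+\rho)\big]\\
 &+\int\Big[\tf34\chi k\ga^2\eta^2-(\chi k)'\big(\re(\bar gw)-\tf12\ga\eta\eta_r\big)\Big]+\int\mathcal R,
\end{split}
\end{equation}
where
\[
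 \mathcal R:=\tf32\ga\tau\big[\tf14\eta_r^2-j^2+\ga(\tf12\eta^2+\tf13\eta^3)\big]-\tau'\re(\bar gw)+\tf14(3\ga\tau'+\ga'\tau)\eta\eta_r .
\]
\end{prop}

\begin{proof}
Let $Y:=\ga X$. We have
\[
 X^\sharp=\tau+\chi k,\qquad \dv X=2p+X^\sharp,\qquad X\ga'=\chi k\ga,\qquad Y'=\ga(p+\chi k),\qquad Y^\sharp=\ga\tau .
\]
Since $g=\dv w$ and $(Xw)_r=Xg-X^\sharp w$,
\begin{equation}\label{dI1}
 \p_t\int X\im(\bar wg)=\im\int\bar w_t\,(2Xg-X^\sharp w).
\end{equation}
We insert $w_t=i(g-\ga\eta z)_r$. The linear part is
\[
 -\re\int\bar g_r(2Xg-X^\sharp w)=\int\big[2p|g|^2-(X^\sharp)'\re(\bar gw)\big].
\]
The nonlinear part consists of three terms. By \eqref{ibp} and \eqref{alg}, they are
\begin{align*}
 \re\int\ga\eta_r\bar z\,(2Xg-X^\sharp w)&=\int\big[-2Y\eta_r|w|^2-\tf12\chi k\ga\,\eta_r^2\big],\\
 \re\int\ga\eta\bar w\,(2Xg-X^\sharp w)&=\int\big[-Y\eta_r|w|^2-\chi k\ga\,\eta|w|^2\big],\\
 \re\int\ga'\eta\bar z\,(2Xg-X^\sharp w)&=\int\big[2\chi k\ga\,\eta\re(\bar zg)-\tf12\ga'X^\sharp\eta\eta_r\big].
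\end{align*}
Adding them, and using \eqref{ibp2} with $f(\eta)=\eta$ and the weight $\chi k\ga$, we get
\begin{equation}\label{I1}
\begin{split}
 \p_t\int X\im(\bar wg)=\int\big[&2p|g|^2-(\tau+\chi k)'\re(\bar gw)-3Y\eta_r|w|^2\\
 &+3\chi k\ga\,\eta\re(\bar zg)+\tf12\big(\ga(\chi k)'-\ga'\tau\big)\eta\eta_r\big].
\end{split}
\end{equation}

For the second part of $W_X$, we have $\int Y\eta_tj=-\int Y^\sharp j^2$ by \eqref{laws} and \eqref{ibp}. The three terms in \eqref{mom} with $Z=Y\eta$ are
\begin{align*}
 \int\tf12(\dv Z)_r\eta_r&=\int\big[(Y'+\tf14Y^\sharp)\eta_r^2+(Y'+\tf12Y^\sharp)'\eta\eta_r\big],\\
 \int2Z_r|w|^2&=\int\big[2Y'\eta|w|^2+2Y\eta_r|w|^2\big],\\
 -\int Z\rho\,\s_r&=\int\big[\dv(\ga Y)(\tf12\eta^2+\tf13\eta^3)-Y\ga'(\eta^2+\eta^3)\big].
\end{align*}
Here $\dv(\ga Y)=\ga^2(2p+\tau+3\chi k)$ and $Y\ga'=\chi k\ga^2$. Using \eqref{ibp2} with the weight $2Y'$, we obtain
\begin{equation}\label{I2}
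\begin{split}
 \p_t\int Y\eta j=\int\big[&2Y\eta_r|w|^2-2\ga(p+\chi k)\eta\re(\bar zg)+\ga\tau(\tf14\eta_r^2-j^2)+\tf12(\ga\tau)'\eta\eta_r\\
 &+\ga^2(2p+\tau)(\tf12\eta^2+\tf13\eta^3)+\tf12\chi k\ga^2\eta^2\big].
\end{split}
\end{equation}
We add $\frac32$ times \eqref{I2} to \eqref{I1}. The terms $Y\eta_r|w|^2$ and $\chi k\ga\,\eta\re(\bar zg)$ cancel, and \eqref{id} remains.
\end{proof}

\subsection{Coercivity}
For $X=r$ we have $\mathcal R=0$, and we now show that the rest of \eqref{id} is positive. We include a cut-off and a forcing term, as needed in Section \ref{s:led}.

\begin{prop}\label{prop:core}
Let $R\ge1$ and $X=r\kappa_R$. Let $z(t,r)$ be smooth and even in $r$, with $U|z|\lec1$ and
\[
 z_t=i(g-\s z)+F .
\]
Then, with constants independent of $R$,
\begin{equation}\label{core}
\begin{split}
 \p_tW_X(z)\ge{}& c\int_{r<R}\big(r^{-2}|w|^2+\ga\eta^2\big)-C\int_{R<r<2R}\big(|g|^2+e\big)\\
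 &-C\int_{r<2R}\big(r^2|F_r|^2+r|F||w|\big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
The derivative $\p_tW_X$ is linear in $z_t$, and the proof of Proposition \ref{prop:id} is a computation at a fixed time. Hence $\p_tW_X=K+K_F$, where $K$ is the right side of \eqref{id} and $K_F$ is the contribution of $F$. Let
\[
 B:=\int_{R<r<2R}(|g|^2+e).
\]
For $r\ge1$ we have $\ga\sim1$, $|z|\lec1$ and $|j|+|\eta_r|\lec|w|$. Also $|\chi'|+|\tau|+|\tau'|\lec1$ for $\chi=\kappa_R$. So every term of \eqref{id} that contains a derivative of $\chi$ is $O(B)$. The same is true in the integrations by parts below.

\smallskip
{\bf Step 1.} The terms created by the vortex.

By \eqref{ibp}, the second integral in \eqref{id} equals
\[
 \int\chi\Big[\tf12A^\sharp|w|^2+\tf14\big(3k\ga^2+\dv(\ga A)\big)\eta^2\Big]+O(B).
\]
Lemma \ref{lem:U} gives $A^\sharp\ge0$ and
\[
 3k\ga^2+\dv(\ga A)=k\ga^2+\ga'A+4\ga(1-\ga)\ge4\ga(1-\ga).
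\]
Therefore
\begin{equation}\label{K1}
 K\ge\int\chi\big[2|g|^2-3\ga\eta\re(\bar zg)+\ga^2\eta^2(\tf12+\rho)+\ga(1-\ga)\eta^2\big]-CB .
\end{equation}

\smallskip
{\bf Step 2.} Completing the square.

Let $\eta_\pm:=\max(\pm\eta,0)$ and
\[
 f:=\tf12\eta_+-\tf34\eta_-,\qquad \alpha:=\frac{2+k}{2r},\qquad S:=g-\alpha w-\ga fz .
\]
Then $3\eta=4f+\eta_+$. By \eqref{ibp2},
\[
 -\int\chi\ga\eta_+\re(\bar zg)\ge\frac12\int\chi\ga'\eta_+\eta_r-CB .
\]
Expanding $|S|^2$, we have
\[
 2|g|^2-4\ga f\re(\bar zg)=2|S|^2+4\alpha\re(\bar gw)-2\alpha^2|w|^2-2\ga^2f^2\rho-2\alpha\ga f\eta_r .
\]
We insert both formulas in \eqref{K1} and apply \eqref{ibp} to $\re(\bar gw)$. This gives
\begin{equation}\label{K2}
\begin{split}
 K\ge\int\chi\Big[&2|S|^2+2(\alpha^\sharp-\alpha^2)|w|^2+\ga^2\big(\eta^2(\tf12+\rho)-2f^2\rho\big)\\
 &+\ga(1-\ga)\eta^2+\big(\tf12\ga'\eta_+-2\alpha\ga f\big)\eta_r\Big]-CB .
\end{split}
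\end{equation}
A direct computation gives $\alpha^\sharp=2\alpha^2+A/(2r)\ge2\alpha^2$. The expression $\eta^2(\frac12+\rho)-2f^2\rho$ equals $\eta^2(\frac12-\frac18\rho)$ if $\rho\le1$, and $\frac12\eta^2(1+\rho)$ if $\rho\ge1$. In both cases it is at least $\frac38\eta^2$.

Since $2\alpha\ga=\ga'+2\ga/r$, the last term in \eqref{K2} is
\[
 \big(\tf12\ga'\eta_+-2\alpha\ga f\big)\eta_r=-\tf38\ga'(\eta_-^2)_r-\frac{\ga}r\big(\tf12\eta_+^2+\tf34\eta_-^2\big)_r .
\]
We integrate it by parts. By Lemma \ref{lem:U},
\[
 \dv\ga'=\ga\Big(\frac{2k^2}{r^2}-\frac Ar\Big)\ge-2\ga(1-\ga),\qquad \dv\frac\ga r=\frac{2k\ga}{r^2}\ge0 .
\]
So this term contributes at least $-\frac34\int\chi\ga(1-\ga)\eta^2-CB$. Since $\frac38\ga^2+\frac14\ga(1-\ga)\ge\frac14\ga$, we conclude that
\[
 K\ge\int\chi\big[2|S|^2+2\alpha^2|w|^2+\tf14\ga\eta^2\big]-CB .
\]
Moreover $\alpha\ge1/r$ and $|\ga fz|^2\lec\ga\eta^2$. Hence, after enlarging $C$,
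\begin{equation}\label{K3}
 K\ge c\int_{r<2R}\big(|g|^2+r^{-2}|w|^2+\ga\eta^2\big)-CB .
\end{equation}

\smallskip
{\bf Step 3.} The forcing term.

By \eqref{defW} and \eqref{dI1},
\[
 K_F=\im\int\bar F_r(2Xg-X^\sharp w)+\frac32\int X\ga\big[2j\re(\bar zF)+\eta\im(\bar Fw+\bar zF_r)\big].
\]
Since $|X|\le r$, $|X^\sharp|\lec1$ and $U|z|\lec1$, we get
\[
 |K_F|\lec\int_{r<2R}\big[r|F_r|\big(|g|+r^{-1}|w|+U|\eta|\big)+r|F||w|\big].
\]
Now \eqref{core} follows from \eqref{K3} and Young's inequality.
\end{proof}

\section{Localized virial estimate away from the core}\label{s:ext}

In this section we adapt the argument of \cite{GN} to the sound waves in the region where $|z|$ is close to $1$.

\subsection{The weight}
Write $\p:=r\p_r$. Fix a smooth function $\Lambda$ on $\R$ with $\Lambda=0$ on $(-\infty,0]$, $0\le\Lambda'\le1$, and $\Lambda'=1$ on $[1,\infty)$. For $R\ge1$ and $0<\de\le\frac14$, let
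\[
 N(r):=2\exp\Big(-\de\Lambda\Big(\log\frac r{4R}\Big)\Big).
\]
In this section $X$ denotes the solution of $\p X=NX$ with $X=r^2$ for $r\le4R$. As before we put $\chi:=X/r$ and $p:=X'=N\chi$.

The function $N$ is non-increasing, $|\p N|+|\p^2N|\lec\de N$, and $N\ge2r^{-\de}$ for $r\ge1$. Since $\int_1^\infty N\,dr/r<\infty$, we have $X\le C_R$. From $\p\chi=(N-1)\chi$ we obtain, uniformly in $R$,
\begin{equation}\label{wt}
\begin{gathered}
 \p p\le p,\qquad |\p p|\lec p,\qquad |\p^l\chi|+|\p^lp|\lec\chi\quad(l=0,1,2),\\
 r^{-1/2}\chi\le r^{-1/4}p\quad(r\ge1).
\end{gathered}
\end{equation}
Let $\omega(r):=p(1+r)$. Then $\omega\sim p$ for $r\ge1$, and
\begin{equation}\label{om}
 \omega=2(1+r)\quad(r\le2R),\qquad |\omega'|\lec\omega,\qquad (1+r)^{-1-\de}\le\omega\le C_R .
\end{equation}

\subsection{Monotonicity}
It is essential that $R_0$ and $C_0$ in the next statement do not depend on $R$.

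\begin{prop}\label{prop:ext}
There are $\de_0\in(0,\frac14]$ and $R_0,C_0\ge2$, depending only on $n$ and $E$, with the following property. For $0<\de\le\de_0$, $R\ge R_0$, every smooth solution and every compact interval $I$,
\begin{equation}\label{ext}
 \int_I\Big(\int\omega e\Big)dt\le C_R+C_0\int_I\Big(\int_{r<R_0}e\Big)dt .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{ptw} we may take $R_0$ so large that $|\eta|\le\frac12$ for $r\ge R_0/2$. Let
\[
 X_0:=(1-\kappa_{R_0/2})X,\qquad \la:=\tf12\chi-\tf14p=\tf14(2-N)\chi .
\]
Then $X_0=X$ for $r\ge R_0$, and $\la$ is supported in $r\ge4R$. We define
\[
 M:=M_1-M_2,\qquad M_1:=\int X_0\,\frac{\eta j}\rho,\qquad M_2:=\int\la\ga\,bj=\int r\la\,\zeta j .
\]
Since $X$ and $r\la$ are bounded, \eqref{hardy} with weight $1$ gives $|M|\le C_R$.

To justify the identities below, one first multiplies $X_0$ and $\la$ by $\kappa_\ell$. All the resulting integrands are bounded by $C_R(e+\zeta^2)$, so one can let $\ell\to\infty$. We write $\mathcal E$ for any quantity such that
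\[
 |\mathcal E|\lec\int_{r>R_0}r^{-1/2}\chi\,(e+\zeta^2).
\]
By \eqref{wt} and \eqref{hardy},
\begin{equation}\label{err}
 |\mathcal E|\lec R_0^{-1/4}\int p\,e .
\end{equation}
We will use that $|\eta|+|\zeta|\lec r^{-1/2}$ and $(1-\ga)+k+rA\lec r^{-2}$ for $r\ge1$.

\smallskip
{\bf Step 1.} The renormalized momentum.

On the support of $X_0$ we write $z=\sqrt\rho\,e^{i\theta}$. Then $\eta j/\rho=j-\theta_r$, and \eqref{eqz} and \eqref{alg} give
\[
 \theta_t=\frac{\LL\eta}{2\rho}-\frac{4j^2+\eta_r^2}{4\rho^2}-\s .
\]
We have $\p_tM_1=\int X_0j_t+\int(\dv X_0)\theta_t$. When we apply \eqref{mom}, the terms that are linear in $\eta$ cancel, and we get
\[
 \p_tM_1=\int\Big[2X_0'|w|^2+(\dv X_0)\frac{\eta_r^2-4j^2}{4\rho^2}+\frac\ga2\Big(X_0'+\frac{X_0}r\Big)\eta^2+(\dv X_0)'\frac{\eta\eta_r}{2\rho}\Big].
\]
For $r\le R_0$ the weight does not depend on $R$, and the integrand is bounded by $C_{R_0}e$. For $r\ge R_0$ we have $\dv X_0=p+\chi+\chi k$. Hence
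\begin{equation}\label{M1}
 \p_tM_1\ge\int_{r>R_0}\big[(p-\chi)j^2+\tf14(3p+\chi)\eta_r^2+\tf12(p+\chi)\eta^2\big]+\mathcal E-C_{R_0}\int_{r<R_0}e .
\end{equation}
The coefficient of $j^2$ is negative where $X$ saturates. The role of $M_2$ is to correct this.

\smallskip
{\bf Step 2.} The term with the potential $b$.

Let $Z:=r\la\zeta$. By \eqref{laws} and \eqref{mom}, and since $\rho\,\s_r=\s_r+(\s^2)_r/(2\ga)$,
\[
 \p_tM_2=\int\big[-2\la\ga j^2+\tf12(\dv Z)_r\eta_r+2Z_r|w|^2+\s\dv Z+\tf12\s^2\dv(Z/\ga)\big].
\]
From $\p\zeta=\s-2\zeta$ we get $\dv Z=\la\s+(\p\la+k\la)\zeta$, as well as
\[
 |Z_r|+|\dv(Z/\ga)|\lec r^{-1/2}\chi,\qquad |(\dv Z)_r-\la\ga\eta_r|\lec r^{-1}\chi\,(|\eta|+|\zeta|).
\]
An integration by parts gives
\[
 \int_0^\infty(\p\la)\zeta\s\,r\,dr=-\frac12\int_0^\infty(\p^2\la-2\p\la)\zeta^2\,r\,dr .
\]
Replacing $r\,dr$ by $m\,dr$ on either side produces an error $\mathcal E$. Thus
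\begin{equation}\label{M2}
 -\p_tM_2=\int\big[\la\,(2j^2-\tf12\eta_r^2-\eta^2)+\tf12(\p^2\la-2\p\la)\zeta^2\big]+\mathcal E .
\end{equation}

\smallskip
{\bf Step 3.} The Hardy inequality.

The coefficient of $\zeta^2$ in \eqref{M2} is
\[
 \tf12(\p^2\la-2\p\la)=\tf18(2-N)(N-1)(N-3)\chi+O(\de p).
\]
The first term on the right is non-negative if $N\le1$. If $1\le N\le2$, it is at least $-\chi/16\ge-p/16$. So the coefficient is at least $-p/12$ if $\de_0$ is small. By \eqref{hardy}, the $\zeta^2$ term is then at least $-\frac13\int p\ga\eta^2$.

By the choice of $\la$, all multiples of $\chi$ cancel in the sum of \eqref{M1} and \eqref{M2}. We obtain
\[
 \p_tM\ge\int_{r>R_0}p\,\big[\tf12j^2+\tf78\eta_r^2+(\tf34-\tf13)\eta^2\big]+\mathcal E-C_{R_0}\int_{r<R_0}e .
\]
By \eqref{alg}, the first integral is at least $\frac12\int_{r>R_0}p\,e+\mathcal E$. In view of \eqref{err}, we can fix $R_0$ so large that
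\[
 \p_tM\ge\frac14\int p\,e-C_{R_0}\int_{r<R_0}e .
\]
The constant $C_{R_0}$ depends on neither $R$ nor $\de$. Integrating over $I$ and using $\omega\sim p$ for $r\ge1$, we get \eqref{ext}.
\end{proof}

\section{Integrated local energy decay}\label{s:led}

Let $z$ be a smooth solution, let $I=[t_0,t_1]$, and let $\omega$ be the weight of Section \ref{s:ext}, with $\de\le\de_0$. The quantity to be bounded is
\[
 \M:=\int_{t_0}^{t_1+1}\Big(\int\omega e\Big)dt<\infty .
\]
We abbreviate $\int_I(\int f)\,dt$ as $\iint f$.

\subsection{Increments in time}

\begin{lem}\label{lem:inc}
For $0<s\le1$ we have, uniformly in $R$,
\begin{gather}
 \|z(t+s)-z(t)\|^2\lec s,\qquad U|z(t+s)-z(t)|\lec s^{1/4}r^{-1/2},\label{inc1}\\
 \iint\omega\,|z(t+s)-z(t)|^2\lec s\,\M .\label{inc2}
\end{gather}
\end{lem}

\begin{proof}
Fix $t$. Let $D:=z(t+s)-z(t)$ and $y(s):=\int\omega|D|^2$. We use \eqref{eqz} at time $t+s$, integrate by parts, and recall that $|\omega'|\lec\omega$ and $|\s z|\lec U|\eta|$. This gives
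\begin{align*}
 y'(s)&\lec\int\omega\big[(|D_r|+|D|)\,|w(t+s)|+|D|\,U|\eta(t+s)|\big]\\
 &\lec y(s)+\int\omega\big[e(t)+e(t+s)\big].
\end{align*}
By Gronwall's inequality,
\[
 y(s)\lec\int_0^s\Big(\int\omega\big[e(t)+e(t+s')\big]\Big)ds' .
\]
Integration over $t\in I$ gives \eqref{inc2}. The same argument with $1$ in place of $\omega$ gives the first bound in \eqref{inc1}. Since $m$ is increasing, we have $m|D|^2\le2\|D\|\|D_r\|\lec s^{1/2}$, which is the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:led}}
We may assume that $\de\le\de_0$. Let $h\in(0,R_0^{-3}]$ be a small number to be chosen, and put
\[
 L:=h^{-1/3},\qquad R:=h^{-2},
\]
so that $R_0\le L\le R$. We denote time averages by $f^h(t):=\frac1h\int_0^hf(t+s)\,ds$. Let
\[
 \ti z:=z^h,\qquad D:=z-\ti z,\qquad d(t):=\frac1h\int_0^h|z(t+s)-z(t)|\,ds .
\]
We write $\ti w,\ti g,\ti\eta,\ti\s,\ti e$ for the quantities \eqref{quant} associated with $\ti z$.

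We have $U|\ti z|\lec1$, $\ti w=w^h$, $|D|\le d$ and $U|\eta-\ti\eta|\lec d$. Averaging \eqref{eqz} gives
\[
 |\ti g|\lec h^{-1}|z(t+h)-z(t)|+(U|\eta|)^h .
\]
Hence Lemma \ref{lem:inc} implies
\begin{equation}\label{avg}
 \iint\omega\,d^2\lec h\M,\qquad \iint\omega\big(\ti e+|D_r|^2\big)\lec\M,\qquad \iint\omega|\ti g|^2\lec h^{-1}\M .
\end{equation}
It also implies that $\|D\|+\|D_r\|+\|\ti g\|+\int\ti e\le C_h$ at each time.

\smallskip
{\bf Step 1.} The averaged part.

Let $\cN(z):=|z|^2z$, and let $\cN'$ be its real differential. Then
\[
 \ti z_t=i(\ti g-\ti\s\ti z)+F,\qquad F:=-i\ga\big[\cN(z)^h-\cN(\ti z)\big].
\]
The map $\ga\cN$ has Lipschitz constant $O(1)$ on the disc $|z|\lec1/U$. Hence $|F|\lec d$. Moreover,
\[
 F_r=\frac krF-\frac ih\int_0^h\big[\cN'(Uz(t+s))-\cN'(U\ti z(t))\big]w(t+s)\,ds .
\]
By \eqref{inc1}, we obtain $r|F_r|\lec d+h^{1/4}r^{1/2}|w|^h$. Since $1+r\le\omega$ for $r\le2R$, it follows from \eqref{avg} that
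\[
 \iint_{r<2R}\big(r^2|F_r|^2+r|F||\ti w|\big)\lec h^{1/2}\M,\qquad
 \iint_{R<r<2R}\big(|\ti g|^2+\ti e\big)\lec\frac{\M}{hR}=h\M .
\]
We apply Proposition \ref{prop:core} to $\ti z$ and integrate over $I$. Since $|W_{r\kappa_R}(\ti z)|\le C_h$, we get
\begin{equation}\label{low}
 \iint_{r<R_0}\ti e\le C_h+CR_0^2h^{1/2}\M .
\end{equation}

\smallskip
{\bf Step 2.} The remainder.

We have $D_t=i(\LL D-G)$, where $G:=\s z-(\s z)^h$ satisfies $|G|\lec d$. The usual virial identity with the weight $Z:=r\kappa_L$ reads
\[
 \p_t\int Z\im(\bar DD_r)=\int\Big[2Z'|D_r|^2+(\dv Z)'\re(\bar DD_r)+\re\big(\bar G\,(2ZD_r+D\dv Z)\big)\Big].
\]
Here $Z'=1$ for $r\le L$, $|Z|\le2L$, and $|Z'|+|\dv Z|+|(\dv Z)'|\lec1$. By Young's inequality and \eqref{avg},
\begin{equation}\label{high}
\begin{split}
 \iint_{r<L}|D_r|^2&\le C_h+C\iint_{L<r<2L}|D_r|^2+CL^2\iint_{r<2L}d^2\\
 &\le C_h+C(L^{-1}+L^2h)\M=C_h+2Ch^{1/3}\M .
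\end{split}
\end{equation}

\smallskip
{\bf Step 3.} Absorption.

We have $e\lec\ti e+|D_r|^2+d^2$. Hence \eqref{avg}, \eqref{low} and \eqref{high} give
\[
 \iint_{r<R_0}e\le C_h+CR_0^2h^{1/3}\M .
\]
The interval $[t_1,t_1+1]$ contributes at most $C_R$ to $\M$. So Proposition \ref{prop:ext} yields
\[
 \M\le C_h+CC_0R_0^2h^{1/3}\M .
\]
The constants $C$, $C_0$ and $R_0$ do not depend on $h$. We fix $h$ so small that $CC_0R_0^2h^{1/3}\le\frac12$. Then $\M\le2C_h$, and this bound depends only on $n$, $E$ and $\de$. Since $I$ is arbitrary, \eqref{om} gives \eqref{led} for smooth solutions. The general case follows by approximation, as explained in Section \ref{ss:cauchy}. \qed

\section{Convergence to the vortex}\label{s:conv}

Let $\Gamma(t):=\int\LR r^{-3/2}e(t)$. Theorem \ref{thm:led} says that $\int_\R\Gamma\,dt\lec1$.

\subsection{Data of finite energy}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
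The function $t\mapsto z(t,R_0)$ is continuous and does not vanish. Let $\beta(t)$ be a continuous choice of its argument.

Take any sequence $|t_l|\to\infty$. Since $\Gamma$ is integrable, there are $s_l\to0$ such that $\Gamma(t_l+s_l)\to0$. The first bound in \eqref{inc1} extends to all solutions by approximation, so
\[
 \|\psi(t_l+s_l)-\psi(t_l)\|_{L^2(\R^2)}\to0 .
\]
By \eqref{ptw}, after passing to a subsequence, $\psi(t_l)$ and $\psi(t_l+s_l)$ converge weakly in $H^1_{loc}(\R^2)$ to a common limit $V_nz_\infty(r)$. By the compact Sobolev embedding in the variable $r$, the convergence is also locally uniform in $r>0$.

By lower semicontinuity, the energy density of $z_\infty$ vanishes. So $z_\infty$ is a constant of modulus one, and evaluation at $r=R_0$ gives $e^{i\beta(t_l)}\to z_\infty$. Hence $e^{-i\beta(t_l)}\psi(t_l)\to V_n$. The sequence was arbitrary, so (1) follows.

In particular, $\s(t)\to0$ pointwise for $r>0$, and $\s$ is uniformly bounded. For $q>2$, \eqref{ptw} gives $\int_\ell^\infty|\s|^q\,r\,dr\le C_q\ell^{1-q/2}$ uniformly in $t$. This proves (2).
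\end{proof}

\subsection{Regular data}
We use the next conserved quantity of the 1D equation. As in the modified energies of \cite{PTV}, we express it through the time derivative of the solution.

\begin{proof}[Proof of Theorem \ref{thm:H2}]
The assumption means that $\varphi(0)\in H^2$. By approximation, it suffices to prove the bound for smooth solutions. Let
\[
 u:=Uz,\qquad v:=Uw,\qquad J:=\im(\bar uu_r)=\im(\bar uv),
\]
and
\[
 T:=|u_r|^2-(U')^2=|v|^2+\frac kr\re(\bar uv)+\frac{k^2}{4r^2}\s .
\]
With $\Delta=\p_r^2+r^{-1}\p_r$, the equation is $u_t=i[\Delta u-(n^2r^{-2}+|u|^2-1)u]$. We compute $\im(\bar uu_t)$ and $J_t$, and subtract the same expressions for the stationary solution $U$. This gives
\begin{align*}
 \im(\bar uu_t)&=\tf12\Delta\s-T-(n^2r^{-2}+2\ga-1)\s-\s^2,\\
 J_t&=\big(\tf12\Delta\s-2T-\ga\s-\tf12\s^2\big)_r-2r^{-1}(T-n^2r^{-2}\s).
\end{align*}
We also have $\s_t=-2r^{-1}(rJ)_r$ and
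\[
 \p_t\int_0^\infty|u_t|^2\,r\,dr=-2\int_0^\infty\s_t\im(\bar uu_t)\,r\,dr .
\]
Define
\[
 E_2:=\int_0^\infty\Big[|u_t|^2+J^2-\tf14\s_r^2-\big(n^2r^{-2}+\tf32\ga-1\big)\s^2-\tf12\s^3\Big]r\,dr .
\]
In its derivative the terms $\s_tT$ cancel, and we obtain
\begin{equation}\label{dE2}
 \p_tE_2=-4\int_0^\infty\frac Jr\big(T-n^2r^{-2}\s\big)\,r\,dr .
\end{equation}
By Lemma \ref{lem:bd}, $E_2=\|z_t\|^2+O(1)$.

Put $K:=1+\|z_t\|$, so that $\|g\|\lec K$. From $mw=\int_0^rg\,m\,dr$ we get $|v|\le\|g\|$. From $(m|w|^2)_r\le2m|g||w|$ we get $r|v|^2\le2\|g\|\|w\|$. Thus
\begin{equation}\label{vinf}
 |v|\lec K\LR r^{-1/2}.
\end{equation}
The integrand in \eqref{dE2}, with respect to $r\,dr$, is bounded by a constant times
\begin{equation}\label{dens}
 \frac{|u||v|}r\Big(|v|^2+\frac{|u||v|}r+\frac{|\s|}{r^2}\Big).
\end{equation}
By \eqref{vinf}, the region $r\ge1$ contributes $O(K\Gamma)$.

For $r\le1$, \eqref{estH} gives $|u|/r\lec1+H$ and $|\s|/r^2\lec|\eta(1)|+H+H^2$. So \eqref{dens} is $O(Q^2+Q^4)$, where $Q:=|v|+H+|\eta(1)|$. We have $\eta(1)^2\lec\int_1^2(\eta^2+\eta_r^2)\,dr\lec\Gamma\lec1$. Together with \eqref{estH} and \eqref{vinf}, this gives
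\[
 \int_0^1(Q^2+Q^4)\,r\,dr\lec K^2\Gamma .
\]

We conclude that $|\p_tE_2|\lec(C+E_2)\Gamma$. Since $\int_\R\Gamma\,dt\lec1$, Gronwall's inequality gives $K(t)\lec K(0)$ for all $t$. This is the claimed bound, because $\|\p_t\psi\|_{L^2}^2=2\pi\|z_t\|^2$ and $\|(|\psi|^2-1)\psi\|_{L^2}\lec1$.

It follows that $\psi(t)$ is bounded in $H^2_{loc}(\R^2)$. By compactness, the convergence in Theorem \ref{thm:conv}(1) is strong in $H^1_{loc}\cap L^\infty_{loc}$. Since $|\s|\lec\LR r^{-1/2}$, we also obtain $|\psi(t)|\to U$ uniformly on $\R^2$.
\end{proof}

\end{document}
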